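\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theoremm}{Theorem}
\renewcommand{\thetheoremm}{\Alph{theoremm}}

\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Cc}{\mathcal{C}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\hs}{\mathsf{h}}
\newcommand{\ks}{\mathsf{k}}
\newcommand{\Ts}{\mathsf{T}}
\newcommand{\Ys}{\mathsf{Y}}
\newcommand{\nb}{\mathbf{n}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\indic}[1]{\mathbf{1}_{\{#1\}}}
\newcommand{\eps}{\varepsilon}
\numberwithin{equation}{section}

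\title{Supercritical Brownian multiplicative chaos and the thickest points of planar Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Brownian multiplicative chaos has been constructed for $\gamma<2$ \cite{Jeg20,AHS20} and for $\gamma=2$ \cite{Jeg21}. We treat the whole remaining range $\gamma>2$. After renormalisation, the exponential of the square root of the local times converges in law to a purely atomic stable measure directed by the critical chaos. We also obtain the limit of the extremal level sets, and we show that the centred maximum converges to a Gumbel law shifted by the logarithm of the critical mass. The results hold for local times of circles and for occupation measures of discs, where they solve a problem of Rosen \cite{Ros23}.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Main results}

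Brownian multiplicative chaos is the measure obtained by exponentiating $\gamma$ times the square root of the local times of planar Brownian motion. Its Gaussian counterpart freezes when $\gamma$ exceeds $2$: the mass concentrates on the few points where the field is nearly maximal. In this paper we prove that the same happens for the local times, and we describe these points.

Fix a bounded simply connected domain $D\subset\R^2$ and a point $x_0\in D$. Under $\P$, let $B$ be a Brownian motion started at $x_0$ and stopped at its exit time $\tau$ from $D$. Let $L_{x,\eps}$ be the total local time of $|B-x|$ at $\eps$, that is, the density at $\eps$ of the occupation measure of $|B-x|$. We use the version which is jointly continuous in $x\in D$ and $0<\eps<\mathrm d(x,\partial D)$ \cite[Proposition 1.1]{Jeg20}, and we set $L_{x,\eps}=0$ if the circle is not contained in $D$. The main theorem of Jego \cite{Jeg20} shows that
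\[
\mu_\eps^\gamma(dx):=\sqrt{|\log\eps|}\,\eps^{\gamma^2/2}e^{\gamma\sqrt{L_{x,\eps}/\eps}}\,dx
\]
converges in probability for $\gamma\in(0,2)$, as does a flat measure $\nu^\gamma_\eps$ on the points where $\sqrt{L_{x,\eps}/\eps}=\gamma|\log\eps|+O(1)$. He later reached the critical point.

\begin{theoremm}[Theorem 1.1 of \cite{Jeg21}]\label{th:A}
As $\eps\to0$, $\sqrt{|\log\eps|}\,\mu_\eps^{\gamma=2}$ converges weakly in probability to a random measure $\Mc$ on $D$. Almost surely, $\Mc$ has no atom and $0<\Mc(D)<\infty$.
\end{theoremm}

Our results apply to either of the two fields
\[
H_\eps(x):=\sqrt{\frac{L_{x,\eps}}{\eps}}\quad\text{(circles)},\qquad
H_\eps(x):=\Big(\frac2{\eps^2}\int_0^\tau\indic{|B_s-x|<\eps}\,ds\Big)^{1/2}\quad\text{(discs)}.
\]
In both cases we set $H_\eps(x)=0$ if $\partial D(x,\eps)\not\subset D$. The constants $c_\gamma,c_*$ and the law of $\Cc$ below may depend on the choice of field, but not on $D$ or $x_0$. For $\gamma>2$ let
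\[
\hat\mu_\eps^\gamma(dx):=|\log\eps|^{\gamma}\eps^{2\gamma-2}e^{\gamma H_\eps(x)}\,dx .
\]
For circles, this is $|\log\eps|^{\gamma-1/2}\eps^{-(\gamma-2)^2/2}\mu_\eps^\gamma$.

\begin{theorem}\label{th:super}
Let $\gamma>2$. As $\eps\to0$, $(B,\hat\mu_\eps^\gamma)$ converges in law to $(B,\hat\mu^\gamma)$, for the weak topology of measures on $D$. There is $c_\gamma\in(0,\infty)$ such that for every bounded continuous $\varphi\ge0$,
\[
\E\big[e^{-\hat\mu^\gamma(\varphi)}\,\big|\,B\big]=\exp\Big(-c_\gamma\int_D\varphi^{2/\gamma}\,d\Mc\Big).
\]
\end{theorem}

Thus $\hat\mu^\gamma$ is purely atomic. Once normalised, its masses follow the Poisson--Dirichlet law of parameter $2/\gamma$, and its atoms are independent samples from $\Mc/\Mc(D)$. Since $\hat\mu^\gamma$ is not a function of $B$, convergence in probability fails for $\gamma>2$.

We next consider the flat measures. Let $m(t):=2t-\log t$ and, for Borel sets $A\subset D$ and $I\subset\R$,
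\[
\hat\nu_\eps(A\times I):=\eps^{-2}\,\mathrm{Leb}\big\{x\in A:\ H_\eps(x)-m(|\log\eps|)\in I\big\}.
\]

\begin{theorem}\label{th:extremal}
There exist $c_*\in(0,\infty)$ and a random Radon measure $\Cc$ on $\R$, whose support has maximum $0$, with the following property. As $\eps\to0$, $(B,\hat\nu_\eps)$ converges in law, for the vague topology on $D\times(\R\cup\{+\infty\})$, to
\[
\Big(B,\ \sum_i\delta_{x_i}\otimes\Cc_i(\,\cdot-y_i)\Big).
\]
Here, given $B$, the $(x_i,y_i)$ form a Poisson point process of intensity $c_*\Mc(dx)\,2e^{-2y}dy$, and the $\Cc_i$ are independent copies of $\Cc$.
\end{theorem}

\begin{theorem}\label{th:max}
For all $y\in\R$,
\[
\lim_{\eps\to0}\P\Big(\sup_{x\in D}H_\eps(x)\le2|\log\eps|-\log|\log\eps|+y\Big)=\E\big[\exp\big(-c_*e^{-2y}\Mc(D)\big)\big].
\]
\end{theorem}

If $\partial D$ has zero Lebesgue measure, the proof shows that for discs the convention near the boundary can be dropped.

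\subsection{Relation with other works}

Measures on thick points were first built by Bass, Burdzy and Khoshnevisan \cite{BBK94}. The subcritical range was completed in \cite{Jeg20} and by A\"id\'ekon, Hu and Shi \cite{AHS20}. Together with these works and Theorem \ref{th:A}, Theorem \ref{th:super} determines the behaviour of $\mu_\eps^\gamma$ for every $\gamma>0$.

For discs, the leading order of the maximum is due to Dembo, Peres, Rosen and Zeitouni \cite{DPRZ01}. The sharpest earlier result that we know of is Rosen's \cite{Ros23}: when $D$ is a disc centred at $x_0$, the centred maximum is tight, and its right tail is known up to multiplicative constants. Convergence to a randomly shifted Gumbel law is the first open problem of that paper. Theorem \ref{th:max} proves it and identifies the shift.

Theorems \ref{th:extremal} and \ref{th:max} are continuum versions of Conjecture 1 of \cite{Jeg21}, with clusters added. That conjecture concerns simple random walk on $\mathbb Z^2$, and we do not prove it here. On regular trees, the maximum and the extremal process of the local times were found by Biskup and Louidor \cite{BL21} and by Abe and Biskup \cite{AB25}. For Gaussian fields, the analogues of our theorems are in \cite{BDZ16,BL18,MRV16,BH25}. Limit laws for planar cover times, which concern the smallest local times, were obtained recently in \cite{LS26,Zho26,DRZ26}.

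We borrow several ideas. Barrier events go back to Bramson \cite{Bra78}, and their use to separate the first and last scales to \cite{Aid13,BDZ16}. The zero-dimensional Bessel process is central in \cite{Jeg20,Jeg21}. The decoupling of excursions in Section \ref{sec:L2} follows \cite[Lemma 7.4]{DPRZ01} and \cite[Lemma 5.1]{Jeg20}, and the role of angular increments was brought out in \cite{BRZ20}. Section \ref{sec:conv} is in the spirit of Stein's method with Palm measures \cite{CX04}. Clusters are extracted as in \cite{Mai13}. The energy bound for Feynman--Kac semigroups in Appendix \ref{app:A} is a classical device, see \cite{Wu00}.

\subsection{Organisation of the paper}

We do not cut the domain into independent boxes. Instead we compare two biased laws for $B$: one conditioned on $x$ being an extremal point, the other weighted by the density of the critical chaos at $x$. They asymptotically agree outside any small disc around $x$. Inside the disc, the only visible difference is the cluster of $x$. This gives an integration by parts formula (Proposition \ref{prop:ibp}) and then a differential equation for Laplace transforms.

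The main analytic input is Lemma \ref{lem:disc}. It controls the local times inside a disc uniformly in what the path does outside. Section \ref{sec:first} introduces the good events and proves tightness. Section \ref{sec:L2} bounds second moments. Section \ref{sec:conv} proves the integration by parts formula and Section \ref{sec:final} deduces the theorems. The two lemmas of Section \ref{sec:prelim} whose proofs are postponed are treated in the appendices. We use standard facts on local times, excursions and Bessel processes, for which we refer to \cite{RY99}.

\medskip
\textbf{Notations:} We work with a large parameter $t$ and write
\begin{itemize}
\item[--] $h_s(x):=(e^sL_{x,e^{-s}})^{1/2}$ and $\Mc_t(dx):=te^{2h_t(x)-2t}dx$, so that $\Mc_t\to\Mc$;
\item[--] $\alpha:=m(t)/t\in[3/2,2]$ and $Y_s(x):=\alpha s-h_s(x)$;
\item[--] $X_t(x):=H_{e^{-t}/4}(x)-m(t)$, where the factor $1/4$ leaves room inside $D(x,e^{-t})$;
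\item[--] $\xi_t(dx,dy):=e^{2t}dx\,\delta_{X_t(x)}(dy)$ and $\xi_t^\gamma(dx):=e^{2t+\gamma X_t(x)}dx$;
\item[--] $\zeta(s):=s^{1/10}$ and $\zeta_t(s):=\zeta(s\wedge(t-s))$;
\item[--] $\D$ for the unit disc and $\mathsf g(z,w):=\log|(1-\bar zw)/(z-w)|$ for its Green function.
\end{itemize}
We write $o_J(1)$ for a quantity $a$ such that $\lim_{J\to\infty}\limsup_{t\to\infty}|a|=0$, and likewise for other parameters. Tightness refers to $t\to\infty$. We will use that
\begin{equation}\label{eq:alpha}
e^{-\alpha^2s/2}\le Cs^2e^{-2s}\quad(1\le s\le t),\qquad e^{-\alpha^2t/2}\sim t^2e^{-2t}.
\end{equation}

\section{Preliminaries}\label{sec:prelim}

Throughout, $K$ is a compact subset of $D\setminus\{x_0\}$ and $s_0\ge1$ is an integer with $2e^{-s_0}\le\mathrm d(K,\partial D\cup\{x_0\})$. Constants may depend on $D$, $x_0$ and $K$. Estimates are uniform in $x\in K$, and we often omit $x$.

\subsection{Changing the stopping time}

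Let $R_0:=2\,\mathrm{diam}(D)$ and let $\tau_x$ be the exit time from $D(x,R_0)$. We write $\P^*,\E^*$ when the path is stopped at $\tau_x$ instead of $\tau$. Let $B^{x,k}$ be the stopped path with the time spent in $\overline D(x,e^{-k})$ removed.

\begin{lemma}\label{lem:star}
Let $k>s_0$ and let $F\in[0,1]$ be a function of $B^{x,k}$. There is a function $F^*\in[0,C]$ of $B^{x,k}$ such that $\E[FU]=\E^*[F^*U]$ for every functional $U\ge0$ of the part of the path lying in $\overline D(x,e^{-s_0})$. In particular $\E[U]\le C\E^*[U]$.
\end{lemma}

\begin{proof}
Let $p(z)$ be the probability, starting from $z$, of leaving $D(x,R_0)$ before hitting $\overline D(x,e^{-s_0})$. On $\partial D$ we have $p\ge\log2/\log(R_0e^{s_0})$. If the path avoids $\overline D(x,e^{-s_0})$ during $[\tau,\tau_x]$, let $F^*$ be the value of $F$ for the path stopped at $\tau$, divided by $p(B_\tau)$. Otherwise let $F^*=0$. In the first case $U$ has the same value for both stopping times. The claim is then the Markov property at $\tau$.
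\end{proof}

\subsection{Excursions inside a disc}

Up to a time change, $B-x=e^{-\rho+i\theta}$, where $\rho$ and $\theta$ are independent linear Brownian motions. Then $h_s^2$ is the local time of $\rho$ at level $s$. For $n\ge s_0$, consider the excursions of the unstopped path away from $\partial D(x,e^{-n})$. Index them by local time and rotate each of them to start at angle $0$. The inward and the outward excursions form independent Poisson point processes, independent of the path before it first hits the circle. Let $\Fc_n=\Fc_n(x)$ be generated by this initial piece and the outward excursions. These $\sigma$-fields increase with $n$. Under $\P^*$, $(h_s)_{s\le n}$ is $\Fc_n$-measurable.

Let $\nb$ be the It\^o measure of excursions in $\D$ from the point $1$, normalised so that those reaching radius $e^{-s}$ have mass $1/(2s)$. Let $r\ge0$ and let $a$ be a measurable real function. Take a Poisson point process $(l,e_l)$ of intensity $dl\otimes\nb$, $l\in[0,r^2]$. The angular displacements of the $e_l$ add up to a Cauchy process $\mathsf C$ with $\mathbf E e^{ik\mathsf C_l}=e^{-|k|l/2}$. Rotate $e_l$ by
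\[
\Theta_l:=a(l)+\mathsf C_{l-},
\]
and call $\mathbf P^{r,a}$ the law of the resulting family. Under $\P^*$ and given $\Fc_n$, the excursions in $D(x,e^{-n})$, rescaled to $\D$, have law $\mathbf P^{r,a}$. Here $r=h_n(x)$, and $a(l)$ is the initial angle plus the displacements of the outward excursions before $l$.

Let $\sigma_{z,\eta}$ be the uniform probability measure on the circle, or on the disc, of centre $z$ and radius $\eta$. Under $\mathbf P^{r,a}$, let $\hs(z,\eta)$ be the corresponding field $H_\eta(z)$, computed from all the excursions. For circles we set $\hs(0,1)=r$. H\"older norms include the supremum norm.

\begin{lemma}\label{lem:disc}
The following hold under $\mathbf P^{r,a}$, with constants independent of $r$ and $a$.

(i) Fix $\eta_0>0$. Let $\Delta$ be the $\frac1{14}$-H\"older norm of $\hs-r$ on $\{\eta\ge\eta_0,\ |z|+\eta\le1/2\}$. Then $\mathbf P(\Delta\ge v)\le Ce^{-cv^2}$ for all $v\ge0$.

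(ii) For circles, if $|z|=1/e$ and $d\ge3$, then $\mathbf E\big[e^{2\hs(0,e^{-d})+2\hs(z,e^{-d})}\big]\le Ce^{4r+4d}$.

(iii) There is a random harmonic function $\Hc$ on $\D$ with $\mathbf E\sup_{|z|\le\delta}|\Hc(z)|^6\le C\delta^6$ for $\delta\le1/2$, and with the following property. Fix $J>0$ and $\eta\le1/4$. As $r\to\infty$, with $a$ varying arbitrarily, the processes
\[
\big(\hs(0,e^{-s})-r\big)_{s\in[0,J]}\ \text{(circles)}\qquad\text{and}\qquad\big(\hs(z,\eta)-r-\Hc(z)\big)_{|z|\le1/4}
\]
converge jointly in law, for the uniform topology, to the corresponding averages of a Gaussian free field with covariance $\mathsf g$.
\end{lemma}

The proof is in Appendix \ref{app:A}.

\subsection{Bessel process and Brownian bridges}

By the Ray--Knight theorem, under $\P^*$ and given $\Fc_j$, $(h_s)_{s\ge j}$ is a zero-dimensional Bessel process. Moreover $h_{s_0}^2$ is either zero or exponential with mean $2\log(R_0e^{s_0})$. The Bessel drift is negative, so for $\lambda\in[0,2]$, $v\ge0$ and $T>j\ge s_0$,
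\begin{equation}\label{eq:gauss}
\E^*[e^{\lambda h_T}]\le Ce^{\lambda^2T/2},\qquad\P^*(h_T-h_j\ge v\,|\,\Fc_j)\le e^{-v^2/(2(T-j))}.
\end{equation}
Taking $\lambda=3/2$ gives
\begin{equation}\label{eq:low}
\E^*[e^{2h_T-2T};\,h_T\le3T/2]\le Ce^{-T/8}.
\end{equation}

Let $p_T(a,b)$ be the heat kernel on $\R$. Let $\mathsf P_{a,b},\mathsf E_{a,b}$ refer to a Brownian bridge $Y$ from $a$ to $b$ on the time interval under consideration. Apply Girsanov's theorem to pass from the Bessel process to a Brownian motion with drift $\alpha$. For every functional $\Phi\ge0$ of $(Y_s)_{s\in[j,T]}$ we get
\begin{equation}\label{eq:girsanov}
\E^*[\Phi\indic{h_T>0}|\Fc_j]=\sqrt{h_j}\,e^{\alpha h_j-\frac{\alpha^2j}2}e^{-\frac{\alpha^2T}2}\int_{-\infty}^{\alpha T}\frac{e^{\alpha y}}{\sqrt{\alpha T-y}}\,p_{T-j}(Y_j,y)\,\mathsf E_{Y_j,y}[\Phi\,\mathcal E]\,dy,
\end{equation}
where
\[
\mathcal E:=\indic{\forall s\in[j,T],\,Y_s<\alpha s}\exp\Big(-\frac38\int_j^T\frac{ds}{(\alpha s-Y_s)^2}\Big)\le1 .
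\]
Recall that on an interval of length $T$, $\mathsf P_{a,b}(Y\ge0)=1-e^{-2ab/T}$ for $a,b\ge0$. The next lemma collects standard ballot estimates, which we prove in Appendix \ref{app:B}.

\begin{lemma}\label{lem:bridge}
Consider bridges on $[0,T]$, with $T\ge1$ and $a,b\ge0$.

(i) $\mathsf P_{a,b}(Y\ge-\zeta_T)\le C(1+a)(1+b)/T$.

(ii) For every $M$ there is $q_M(k)$, tending to $0$ as $k\to\infty$, such that
\[
\mathsf P_{a,b}\big(Y\ge-\zeta_T,\ \exists s\in[k,T-k]:Y_s\le M\zeta_T(s)\big)\le q_M(k)(1+a)(1+b)/T.
\]

(iii) $\mathsf P_{a,b}(\exists s:Y_s>a+k+s/4\,|\,Y\ge0)\to0$ as $k\to\infty$, uniformly in $T$, $a>0$ and $0<b\le T/8$.
\end{lemma}

\section{First moment estimates}\label{sec:first}

For $\beta\ge2$, $x\in K$ and an interval $I\subset[s_0,t]$, define the good events
\[
G_I(x):=\{\forall s\in I,\ Y_s(x)\ge\zeta_t(s)-\beta\},\qquad G(x):=G_{[s_0,t]}(x).
\]
We use two weights, one for extremal points and one for the critical chaos:
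\[
w^1:=e^{2t}\indic{Y_t\le\beta},\qquad w^2:=t^{-1}e^{2t-2Y_t}\indic{\sqrt t/\beta\le Y_t\le\beta\sqrt t},\qquad W^i:=w^i\one_G .
\]
Note that $t^{-1}e^{2t-2Y_t}$ is the density of $\Mc_t$. The truncated measures on $K$ are
\[
\widetilde\xi_t(dx,dy):=W^1(x)\,dx\,\delta_{X_t(x)}(dy),\qquad\widetilde\Mc_t(dx):=W^2(x)\,dx .
\]
They increase with $\beta$. We prove two propositions in this section.

\begin{proposition}\label{prop:good}
For every bounded interval $I$, $(\xi_t-\widetilde\xi_t)(K\times I)$ and $(\Mc_t-\widetilde\Mc_t)(K)$ tend to $0$ in probability as $t\to\infty$ and then $\beta\to\infty$.
\end{proposition}

\begin{proposition}\label{prop:tight}
Let $\gamma>2$ and $N_\delta:=\{x\in D:\mathrm d(x,\partial D\cup\{x_0\})<\delta\}$.

(i) $\xi_t^\gamma(D)$ and $\sup_K(X_t)_+$ are tight. Moreover $\xi_t^\gamma(N_\delta)$ and $\xi_t^\gamma(\{|X_t|>M\})$ tend to $0$ in probability as $t\to\infty$ and then $\delta\to0$, $M\to\infty$.

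(ii) For all $y'<y$, $\P\big(\sup_DX_t>y,\ \xi_t(D\times[y',\infty))<c\big)\to0$ as $t\to\infty$ and then $c\to0$.
\end{proposition}

We start with estimates involving the weaker barrier
\[
E_T(x):=\{\forall s\in[s_0,T],\ Y_s(x)\ge-\zeta_t(s)-\beta\}.
\]

\begin{lemma}\label{lem:one}
(i) For $s_0+1\le T\le t$ and $y\in\R$, with $C$ independent of $\beta$,
\[
\P^*(E_T,\ Y_T\in[y,y+1])\le C(\beta+\zeta_t(T)+|y|)^2e^{\alpha y-2T}.
\]
(ii) For $s_0\le j\le3t/4$ and $i=1,2$,
\[
\E^*\big[w^i\indic{Y\ge-\beta\text{ on }[j,t]}\,\big|\,\Fc_j\big]\le u_j(h_j),\qquad u_j(r):=C_\beta j^4e^{2r-2j}\indic{r\le2j+\beta}.
\]
In particular $\E^*[W^i]\le C_\beta$.

(iii) For fixed $\beta$, $\E^*[w^i;\,E_t,\ \exists s\in[k,t-k]:Y_s\le\zeta_t(s)]=o_k(1)$.

(iv) For fixed $\beta$, $\E^*\big[te^{2h_t-2t};\,E_t,\ Y_t\notin[\sqrt t/M,M\sqrt t]\big]=o_M(1)$.
\end{lemma}

\begin{proof}
For (i), suppose first that $y>T/2$. By \eqref{eq:gauss} with $\lambda=\alpha$ and \eqref{eq:alpha}, the probability is at most $CT^2e^{\alpha y-2T}$, which suffices. Suppose now that $y\le T/2$, and let $b:=\beta+\zeta(s_0)+\zeta_t(T)$. By subadditivity of $\zeta$, the event $E_T$ implies $Y_s+b\ge-\zeta_{T-s_0}(s-s_0)$ on $[s_0,T]$. Apply \eqref{eq:girsanov} with $j=s_0$, Lemma \ref{lem:bridge}(i) and $Y_{s_0}\le2s_0$. This gives the bound
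\[
C\,T^2e^{-2T}\cdot e^{\alpha y}T^{-1/2}\cdot T^{-3/2}\,b\,(b+|y|).
\]

For the other claims, \eqref{eq:alpha} shows that for $-\beta\le y\le t/2$ the factor $e^{-\alpha^2t/2}e^{\alpha y}(\alpha t-y)^{-1/2}$ in \eqref{eq:girsanov} is at most $Ct^{3/2}e^{\alpha y-2t}$. Multiplied by $w^1$, it is at most $C_\beta t^{3/2}\indic{y\le\beta}$. Multiplied by the density of $\Mc_t$, it is at most $C_\beta t^{1/2}$.

In (ii), the heat kernel times the probability of the barrier is at most $C_\beta j(1+y+\beta)t^{-3/2}$, so the integral over $y$ contributes $C_\beta j$. The prefactor $\sqrt{h_j}e^{\alpha h_j-\alpha^2j/2}$ is at most $C_\beta j^{5/2}e^{2h_j-2j}$. Claim (iii) is the same computation with $j=s_0$ and Lemma \ref{lem:bridge}(ii). In (iv), the values $Y_t>t/2$ are negligible by \eqref{eq:low}. For the others we keep the Gaussian factor of the heat kernel, and Lemma \ref{lem:bridge}(i) bounds the upper limit by $C_\beta\int_{\R_+\setminus[1/M,M]}ve^{-v^2/4}dv$.
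\end{proof}

For $n\ge s_0$, let $K_n\subset K$ be an $e^{-n}/10$-net of $K$ with at most $Ce^{2n}$ points.

\begin{lemma}\label{lem:barrier}
$\P(E_t(x)\text{ holds for all }x\in K)=1-o_\beta(1)$.
\end{lemma}

\begin{proof}
Suppose that the barrier is crossed. Let $s$ be the infimum of the levels at which this happens for some point of $K$. By continuity, $Y_s(x')\le-\zeta_t(s)-\beta$ for some $x'\in K$. The case $s<s_0+2$ has probability $o_\beta(1)$, because $h$ is bounded on $K\times[s_0,s_0+2]$.

Otherwise let $n:=\lfloor s\rfloor-1$ and $b:=\beta+\zeta_t(n)$, and choose $x\in K_n$ within $e^{-n}/10$ of $x'$. Then $E_n(x)$ holds. Let $\Delta$ be the variable of Lemma \ref{lem:disc}(i) for circles in $D(x,e^{-n})$, with $\eta_0=e^{-2}$. Since $h_s(x')\le h_n(x)+\Delta$, we have $\Delta\ge Y_n(x)+b-2$. We condition on $\Fc_n(x)$ and use Lemmas \ref{lem:star}, \ref{lem:disc}(i) and \ref{lem:one}(i). For given $n$ and $x$, these two events occur together with probability at most
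\[
C\sum_{p\ge0}(b+p)^2e^{\alpha(p-b)-2n}e^{-c(p-2)_+^2}\le Ce^{-2n-\beta-\zeta_t(n)}.
\]
The sum over $x\in K_n$ and over $n$ is at most $Ce^{-\beta}$.
\end{proof}

Let $\Delta_t(x)$ be the $\frac1{14}$-H\"older norm of $z\mapsto X_t(x+e^{-t}z)+Y_t(x)$ on $\{|z|\le1/4\}$. Lemmas \ref{lem:star}, \ref{lem:disc}(i) and \ref{lem:one}(i) give
\begin{equation}\label{eq:joint}
\P\big(E_t(x),\ Y_t(x)\in[y,y+1],\ \Delta_t(x)\ge v\big)\le C(\beta+|y|)^2e^{\alpha y-2t-cv^2}.
\end{equation}
We have $|X_t+Y_t|\le\Delta_t$, and $Y_t\ge-\beta$ on $E_t$. Hence for $\gamma>2$,
\begin{equation}\label{eq:gamma}
\E[e^{2t+\gamma X_t};E_t]\le C_{\beta,\gamma},\qquad\E[e^{2t+\gamma X_t};E_t,\ |Y_t|+\Delta_t>M]=o_M(1).
\end{equation}

\begin{proof}[Proof of Proposition \ref{prop:good}]
By Lemma \ref{lem:barrier}, we may restrict the measures to the points $x$ where $E_t(x)$ holds with a large fixed parameter $\beta_0$. By \eqref{eq:gamma} and Lemma \ref{lem:one}(iv), we may further impose $Y_t\le M$, respectively $Y_t\in[\sqrt t/M,M\sqrt t]$, for a large fixed $M\ge\beta_0$. Let $\beta\ge M$. If $G(x)$ fails at such a point, then $Y_s\le\zeta_t(s)$ for some $s$ with $2\zeta_t(s)\ge\beta-\beta_0$. By Lemma \ref{lem:one}(iii) with parameter $M$, these points have expected mass $o_\beta(1)$.
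\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tight}]
We first work in $K$. Lemma \ref{lem:barrier} and \eqref{eq:gamma} show that $\xi^\gamma_t(K)$ is tight. They also show that $\xi_t^\gamma(K\cap\{|X_t|>M\})$ is small in probability for large $M$, and that so is $\xi_t^\gamma(A)$ when $A\subset K$ has small Lebesgue measure.

Fix $y$. By \eqref{eq:joint}, the expected number of $x\in K_t$ such that $E_t(x)$ holds and $\Delta_t(x)\ge\max(M,Y_t(x)+y)$ is $o_M(1)$. If $x'\in K$ satisfies $X_t(x')>y$ and $x$ is its nearest point in $K_t$, then $\Delta_t(x)\ge Y_t(x)+y$. So, with high probability, $\Delta_t(x)\le M$ and $X_t(x')\le\beta+M$ for all such $x'$. This proves that $\sup_K(X_t)_+$ is tight. It also proves that for $y'<y$, with probability tending to $1$ as $t\to\infty$ and then $c\to0$,
\begin{equation}\label{eq:spike}
x'\in K,\ X_t(x')>y\quad\Longrightarrow\quad X_t\ge y'\text{ on }D(x',ce^{-t}).
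\end{equation}

It remains to show that $\xi_t^\gamma(N_\delta)$ and $\P(\sup_{N_\delta}X_t>y)$ are small for small $\delta$. Near $\partial D$, bound $X_t$ by the field $X_t'$ obtained by stopping the path on leaving a large disc $D'\supset\overline D$. Apply the above to $D'$ and a compact neighbourhood of $\partial D$. Since $\mathrm{Leb}(N_{2\delta})\to0$, the mass that $e^{2t+\gamma X_t'}dx$ gives to the boundary part of $N_{2\delta}$ is small in probability. If $X_t(x')>y$, then $D(x',e^{-t}/4)\subset D$. So \eqref{eq:spike} for $X'_t$ also excludes such points $x'$ near $\partial D$.

Near $x_0$ we randomise the starting time. Let $B'$ be a Brownian motion started at distance $3$ from $x_0$, and let $D'$ be a disc containing the $4$-neighbourhood of $D$. Denote by $X_t'$ and $\xi_t'$ the objects $X_t$ and $\xi_t^\gamma$ built from $B'$ and $D'$. Let $V$ be independent and uniform in $[0,1]$, and realise $B$ from $x_0+B'_{V+\cdot}-B'_V$. The event
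\[
E':=\{B'[0,V]\subset D',\ |B'_V-x_0|\le1\}
\]
has positive probability and is independent of $B$. On $E'$ we have $X_t(x_0+z)\le X'_t(B'_V+z)$ for small $z$. With $K':=\overline D(x_0,2)$,
\[
\E\big[\one_{E'}\,\xi'_t(D(B'_V,2\delta))\,\big|\,B'\big]\le\xi'_t(K')\,\sup_z\int_0^1\indic{|B'_s-z|\le2\delta}\,ds .
\]
The first factor is tight and the second tends to $0$ almost surely with $\delta$. So $\xi_t^\gamma(D(x_0,\delta))$ is small in probability. By \eqref{eq:spike} for $X_t'$ on $K'$, $\P(\sup_{D(x_0,\delta)}X_t>y)$ is small too.
\end{proof}

\section{Uniform integrability}\label{sec:L2}

\begin{proposition}\label{prop:L2}
Fix $\beta\ge2$.

(i) For $i=1,2$, $\limsup_{t\to\infty}\E\big[\big(\int_KW^i(x)dx\big)^2\big]<\infty$.

(ii) As $t\to\infty$ and then $k,R\to\infty$, the integral
\[
\iint_{K^2}\E[W^i(x)W^{i'}(x')]\indic{|x-x'|\le2e^{-k}}\,dx\,dx'
\]
tends to $0$ if $(i,i')\ne(1,1)$. It also does for $(i,i')=(1,1)$ if it is restricted to $|x-x'|\ge Re^{-t}$.
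\end{proposition}

\begin{proof}
Constants may depend on $\beta$. Write $|x-x'|=e^{-n-1}$. We can cover $K$ by finitely many small sets, so we only need to consider $n$ larger than a constant. We claim that
\begin{equation}\label{eq:two}
\E[W^i(x)W^{i'}(x')]\le C\begin{cases}n^8e^{2n-2\zeta(n)}&\text{if }n\le t/2,\\(t-n)^5e^{2n-2\zeta(t-n)}&\text{if }t/2<n\le t-3,\\e^{2t}&\text{if }n>t-3,\end{cases}
\end{equation}
with an extra factor $1/t$ in the last two cases if $(i,i')\ne(1,1)$. The area element is a multiple of $e^{-2n}dn$, so both statements follow. We will use that
\begin{equation}\label{eq:point}
w^1\le Ce^{2t-2Y_t},\qquad w^2\le t^{-1}e^{2t-2Y_t}.
\end{equation}
The third case follows from this, from $Y_t\ge-\beta$ on $G$, and from $\E[W^i]\le C$.

\medskip
\emph{Step 1: $t/2<n\le t-3$.} We use \eqref{eq:point} and keep only the event $G_{[s_0,n]}(x)$. We pass to $\P^*$, condition on $\Fc_n(x)$ and apply Lemma \ref{lem:disc}(ii) with $d=t-n$. The expectation is then at most
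\[
C\E^*\big[e^{4t-4m(t)+4h_n+4(t-n)};G_{[s_0,n]}\big]=Ce^{4n}\,t^{4(t-n)/t}\,\E^*\big[e^{-4Y_n};G_{[s_0,n]}\big].
\]
Since $t-n\ge3$, we have $t^{(t-n)/t}\le t-n$. On $G_{[s_0,n]}$ we have $Y_n\ge\zeta(t-n)-\beta$. By Lemma \ref{lem:one}(i), the last expectation is at most $C(t-n)e^{-2n-2\zeta(t-n)}$.

\medskip
\emph{Step 2: $n\le t/2$.} Let $j:=3n/2$ and $d:=j-n-3$. The discs of radius $e^{-n-3}$ around $x$ and $x'$ are disjoint. For $z\in\{x,x'\}$, consider the $N_z$ successive passages of $B$ from $\partial D(z,e^{-j})$ to $\partial D(z,e^{-n-3})$. Let $\mathcal O$ be generated by the other pieces of the path, with their endpoints. Then $N_x$, $N_{x'}$ and $h_n(x)$ are $\mathcal O$-measurable. Given $\mathcal O$, the passages are independent Brownian motions conditioned on their exit points.

Consider one unconditioned passage, and call its local times of $\rho$ at the levels $s\ge j$ its profile. The profile is a zero-dimensional squared Bessel process started from an exponential variable of mean $2d$. It is determined by the path before the last visit of $\rho$ to $j$. After this visit, $j-\rho$ is an independent three-dimensional Bessel process run until it hits $d$. The angular displacement during that time has Fourier coefficients $kd/\sinh(kd)$. So, given the profile, the density of the exit angle is uniform up to a factor $1+O(de^{-d})$. By Bayes' formula, conditioning on the exit point multiplies the law of the profile by a density between $e^{-1/n^3}$ and $e^{1/n^3}$.

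Let $\mathbf Q_N$ be the law of the sum $(h_s^2)_{s\ge j}$ of $N$ independent unconditioned profiles. It is again that of a zero-dimensional squared Bessel process. Set
\[
b:=2n+\beta-\zeta(n),\qquad N:=N_x+N_{x'}.
\]
We keep from the good events only $\{h_n(x)\le b\}$ and the barriers on $[j,t]$. Lemma \ref{lem:one}(ii) gives
\[
\E[W^i(x)W^{i'}(x')\,|\,\mathcal O]\le\indic{h_n(x)\le b}\,e^{N/n^3}\,\mathbf Q_{N_x}[u_j(h_j)]\,\mathbf Q_{N_{x'}}[u_j(h_j)].
\]
We have $u_j(r)\le e^{Cn^2-r^2}$ and $\mathbf Q_N[e^{-h_j^2}]=(1+2d)^{-N}$. So if $N>n^3$, the right hand side is at most $e^{Cn^2-N}\le1$. If $N\le n^3$, we use the comparison of densities in the other direction, and bound it by
\[
e^2\,\indic{h_n(x)\le b}\,\E[u_j(h_j(x))u_j(h_j(x'))\,|\,\mathcal O].
\]
Lemma \ref{lem:star}, Lemma \ref{lem:disc}(ii) and \eqref{eq:gauss} now give
\begin{align*}
\E[W^i(x)W^{i'}(x')]&\le1+Cn^8\,\E^*\big[e^{2h_j(x)+2h_j(x')-4j};h_n(x)\le b\big]\\
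&\le1+Cn^8\,\E^*\big[e^{4h_n-4n};h_n\le b\big]\le1+Cn^8e^{2b-2n}.
\end{align*}
This is the first case of \eqref{eq:two}.
\end{proof}

\section{Comparison with the critical chaos}\label{sec:conv}

By a rectangle we mean a half-open rectangle $A$, with sides parallel to the axes, such that $\overline A\subset D\setminus\{x_0\}$ and $\Mc(\partial A)=0$ almost surely. The last condition excludes only countably many lines. By Theorem \ref{th:A}, $\Mc_t(A)\to\Mc(A)$ in probability, and there is a rectangle $A_0$ with $\P(\Mc(A_0)>0)>0$. Let $C_c^+$ be the set of nonnegative continuous compactly supported functions on $\R$. From now on $Z$ denotes a Lipschitz function of $(B_{t_1},\dots,B_{t_p})$ with values in $[0,1]$.

\begin{proposition}\label{prop:ibp}
There is a map $\kappa:C_c^+\to[0,\infty)$, independent of $D$ and $x_0$, with the following property. Let $A\subset K$ be a rectangle and $g\in C_c^+$. Let
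\[
S:=\xi_t(f)+\Mc_t(\varphi),
\]
where $f,\varphi\ge0$ are bounded and measurable, $f$ is supported in $K\times I$ for a bounded interval $I$, and $\varphi$ is supported in $K$. Assume that $f(x,\cdot)=g$ for $x\in A$ and that $\inf_A\varphi>0$. Then
\begin{equation}\label{eq:ibp}
\lim_{t\to\infty}\Big(\E\big[Ze^{-S}\xi_t(\one_A\otimes g)\big]-\kappa(g)\,\E\big[Ze^{-S}\Mc_t(A)\big]\Big)=0 .
\end{equation}
Moreover $\kappa\not\equiv0$, $\lambda\mapsto\kappa(\lambda g)/\lambda$ is nonincreasing, and $\kappa(g(\cdot+b))=e^{2b}\kappa(g)$ for all $b\in\R$.
\end{proposition}

We first define approximations of $\kappa$. Let $R\ge0$ and $J\ge1$ with $e^J\ge4R$. Let $\phi$ be a Gaussian free field in $D(0,e^J)$ with covariance $\mathsf g(e^{-J}\cdot,e^{-J}\cdot)$, and let $\phi_v$ be its average on $\partial D(0,e^v)$. For $y\in\R$ set
\[
\Ys_v:=y+2(J-v)-\phi_v,\qquad\chi(z):=\phi(\sigma_{z,1/4})-2J-y,
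\]
and
\begin{gather*}
\Upsilon(y):=\E\Big[\indic{\forall v\in[0,J],\,\Ys_v\ge\zeta(v)-\beta}\indic{\Ys_0\le\beta}\,g(\chi(0))\,e^{-\int_{|z|<R}g(\chi(z))dz}\Big],\\
\kappa_{\beta,R,J}(g):=e^{2J}\int_{-\beta}^\infty(y+\beta)e^{2y}\Upsilon(y)\,dy .
\end{gather*}
The process $s\mapsto\Ys_{J-s}$ is a Brownian motion with drift $2$. By Girsanov's theorem and time reversal, under the measure $e^{2J+2y}dy\otimes\P$ the process $(\Ys_v)$ is a standard Brownian motion started from the measure $e^{2b}db$. The factor $y+\beta=\Ys_J+\beta$ and the barrier then turn $\Ys+\beta$ into a three-dimensional Bessel process $\mathsf R$. So if the factors involving $g$ are omitted, $\kappa_{\beta,R,J}$ becomes
\[
\int_{-\beta}^\beta e^{2b}(b+\beta)\,\P\big(\forall v\le J,\ \mathsf R_v\ge\zeta(v)\,\big|\,\mathsf R_0=b+\beta\big)\,db .
\]
For $b\ge0$ this probability is bounded below uniformly in $J$ and $\beta$, since $\mathsf R_v/\zeta(v)\to\infty$ almost surely. Also, $\chi(0)+\Ys_0$ is a centred Gaussian variable of fixed variance, independent of $\Ys$. Restricting to $b\in[0,1]$ for the lower bound, we obtain
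\begin{equation}\label{eq:kappa}
\kappa_{\beta,R,J}(g)\le C_\beta\|g\|_\infty,\qquad\kappa_{\beta,0,J}(g)\ge c>0\quad\text{if }g\ge1\text{ on }[-2,1].
\end{equation}

\begin{lemma}\label{lem:palm}
Fix $\beta\ge2$, $R\ge0$, $k>s_0$ and $g\in C_c^+$. Let $c_\beta:=e^{-1/(2\beta^2)}-e^{-\beta^2/2}$ and
\[
U(x):=g(X_t(x))\exp\big(-\xi_t(\one_{D(x,Re^{-t})}\otimes g)\big).
\]
Uniformly in $x\in K$ and in functions $F\in[0,1]$ of $B^{x,k}$,
\[
\E[FW^1(x)U(x)]=c_\beta^{-1}\kappa_{\beta,R,J}(g)\,\E[FW^2(x)]+o_J(1).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{lem:star} we may work under $\P^*$, with $F\in[0,C]$. Let $T:=t-J$. The proof has four steps.

\medskip
\emph{Step 1: straightening the barrier.} By Lemma \ref{lem:one}(iii), replacing $G_{[J,T]}$ by $\{Y\ge-\beta\text{ on }[J,T]\}$ in $W^1$ and $W^2$ costs $o_J(1)$. In $W^2$ we make the same replacement on $[T,t]$. Indeed, consider a bridge from a bounded point to a point above $\sqrt t/\beta$. It goes below $\zeta(J)$ during its last $J$ units of time with probability $O(e^{-c(\beta,J)t})$, which is negligible in \eqref{eq:girsanov}. We keep the notation $W^i$ for the new weights. Lemma \ref{lem:one}(ii) still applies to them.

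\medskip
\emph{Step 2: decoupling the outside.} Call crossing a time interval during which $\rho$ goes from one end of $(k,J)$ to the other while staying inside. Removing the crossings leaves outer segments, on which $\rho<J$, and inner segments, on which $\rho>k$. The variable $F$ is a function of the outer segments. For large $t$, $U$ is a function of the inner ones. The weights are functions of $\rho$.

Given $\rho$, the increments of $\theta$ over the segments and the crossings are independent. The increment over a crossing $I$, modulo $2\pi$, is within total variation distance $Ce^{-|I|/2}$ of the uniform law. Suppose that all these increments are replaced by uniform ones. The outer and inner segments then become independent given $\rho$. The conditional expectation $\tilde F$ of $F$ then depends only on the radial parts of the outer segments, so it is $\Fc_J$-measurable. Therefore
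\[
\big|\E^*[FU|\rho]-\tilde F\,\E^*[U|\rho]\big|+\big|\E^*[F|\rho]-\tilde F\big|\le C\min\Big(1,\sum_Ie^{-|I|/2}\Big).
\]

Consider the $\Fc_J$-measurable event that there are at most $2J^2$ crossings and that each lasts at least $\sqrt J$. On it, the right hand side is at most $CJ^2e^{-\sqrt J/2}$. For large $J$, a path at level $k$ reaches level $J$ before $\tau_x$ with probability at most $1/2$. The duration of a crossing is the hitting time of $J-k$ by a three-dimensional Bessel process. So the event fails with probability at most $Ce^{-cJ^{3/2}}$. On the other hand, $\E^*[W^i|\Fc_J]\le C_\beta J^4e^{2J}$ and $\E^*[W^i]\le C_\beta$ by Lemma \ref{lem:one}(ii). Hence replacing $F$ by $\tilde F$ costs $o_J(1)$ in both expectations.

By Lemma \ref{lem:one}(ii) and \eqref{eq:low}, we may also insert $\indic{h_J>3J/2}$ at a cost $C_\beta J^4e^{-J/8}$. Set
\[
F':=\tilde F\,\one_{G_{[s_0,J]}}\indic{h_J>3J/2}.
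\]

\emph{Step 3: the last scales.} This step only concerns $W^1$. If $Y_T\ge y$ and $Y_t\le\beta$, then $h_t-h_T\ge\alpha J+y-\beta$. By Lemma \ref{lem:one}(i) and \eqref{eq:gauss}, the event $\{Y_T>J\}$ contributes at most
\[
C_\beta\sum_{y\ge J-1}y^2e^{2J+\alpha y}e^{-(\alpha J+y-\beta)^2/(2J)}=o_J(1).
\]
The values $y>J$ contribute $o_J(1)$ to $\kappa_{\beta,R,J}$ for the same reason. Lemma \ref{lem:one}(i) also gives
\begin{equation}\label{eq:crude}
e^{2t}\,\P^*(E_T,\ Y_T\le J)\le C_\beta J^2e^{4J}.
\end{equation}

Condition on $\Fc_T$, with $Y_T=y\in[-\beta,J]$, and rescale $D(x,e^{-T})$ to $\D$. With $r=\alpha T-y$,
\[
Y_{t-v}=y+\alpha(J-v)-\big(\hs(0,e^{v-J})-r\big),\qquad X_t(x+e^{-t}z)=\big(\hs(e^{-J}z,e^{-J}/4)-r\big)-\alpha J-y .
\]
Define $U'$ like $U$, after subtracting $\Hc(e^{-J}z)$ from $X_t(x+e^{-t}z)$. By Lemma \ref{lem:disc}(iii), $\sup_{|z|\le R}|\Hc(e^{-J}z)|\le e^{-J/6}$ outside an event of conditional probability at most $C_Re^{-5J}$. This event contributes $o_J(1)$ by \eqref{eq:crude}. Outside it, $|U-U'|$ is uniformly small for large $J$, since $g$ is uniformly continuous. So we may replace $U$ by $U'$.

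The variables $\Ys_0$ and $\min_v(\Ys_v-\zeta(v))$ have no atoms. Lemma \ref{lem:disc}(iii) therefore shows that, as $t\to\infty$, uniformly in $y\in[-\beta,J]$ and in the conditioning,
\[
\E^*\big[\one_{G_{[T,t]}}\indic{Y_t\le\beta}U'\,\big|\,\Fc_T\big]=\Upsilon(y)+o(1).
\]
Using \eqref{eq:crude} once more, we are left with comparing
\[
I_1:=e^{2t}\,\E^*\big[F'\indic{Y\ge-\beta\text{ on }[J,T]}\indic{Y_T\le J}\Upsilon(Y_T)\big]\quad\text{and}\quad I_2:=\E^*\big[F'w^2\indic{Y\ge-\beta\text{ on }[J,t]}\big].
\]

\emph{Step 4: the intermediate scales.} We apply \eqref{eq:girsanov} with $j=J$, up to time $T$ for $I_1$ and up to time $t$ for $I_2$. Where $F'\neq0$, the bridge starts from $Y_J\in[-\beta,J/2]$. It ends at some $y\in[-\beta,\beta\sqrt t]$. Condition it to stay above $-\beta$. By Lemma \ref{lem:bridge}(iii) with $k=J/4$, it then satisfies $Y_s\le s$ for all $s\ge J$ with probability $1-o_J(1)$. In that case $\mathcal E\ge e^{-3/(2J)}$. So dropping $\mathcal E$ only costs a factor $1+o_J(1)$.

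As $t\to\infty$, the heat kernel times the probability of the barrier is equivalent to
\[
\sqrt{2/\pi}\,(Y_J+\beta)(y+\beta)\,t^{-3/2}e^{-y^2/(2t)},
\]
uniformly in the above ranges. We also have $e^{2t-\alpha^2T/2}\sim t^2e^{2J}$ and $e^{(\alpha-2)y}\to1$, and the square root in the denominator of \eqref{eq:girsanov} is equivalent to $\sqrt{2t}$. Let
\[
\Pi:=\pi^{-1/2}\,\E^*\big[F'(Y_J+\beta)\sqrt{h_J}\,e^{\alpha h_J-\alpha^2J/2}\big].
\]
We obtain
\begin{align*}
I_1&=(1+o_J(1))\,\Pi\,e^{2J}\int_{-\beta}^J(y+\beta)e^{2y}\Upsilon(y)\,dy,\\
I_2&=(1+o_J(1))\,\Pi\int_{\sqrt t/\beta}^{\beta\sqrt t}\frac yt\,e^{-y^2/(2t)}dy=(1+o_J(1))\,c_\beta\,\Pi .
\end{align*}
Since $I_2\le C_\beta$, the second line shows that $\Pi$ is bounded. The lemma follows from the upper bound in \eqref{eq:kappa}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ibp}]
The quantity $\kappa_{\beta,R,J}$ decreases with $R$ and increases with $\beta$. Define
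\[
\kappa_\beta(g):=\lim_{R\to\infty}\limsup_{J\to\infty}\kappa_{\beta,R,J}(g),\qquad\kappa(g):=\lim_{\beta\to\infty}\kappa_\beta(g).
\]
The monotonicity in $\lambda$ is clear from the definition. The change of variable $y\to y+b$ gives
\[
e^{2b}\kappa_{\beta-|b|}(g)\le\kappa_\beta(g(\cdot+b))\le e^{2b}\kappa_{\beta+|b|}(g),
\]
which proves the covariance under shifts.

Fix $\beta$. Let $Z_x$ be the function $Z$ evaluated at $B^{x,k}$. The largest time spent by $B$ in a disc of radius $e^{-k}$ tends to $0$, so $\sup_x|Z-Z_x|\to0$ almost surely as $k\to\infty$. Let $S_{\rm far}(x)$ be the contribution to $S$ of the points outside $D(x,2e^{-k})$. Let $S_{\rm cl}(x)$ be the contribution to $\xi_t(f)$ of the points in $D(x,Re^{-t})$. For large $t$, $F_x:=Z_xe^{-S_{\rm far}(x)}$ is a function of $B^{x,k}$. We claim that, as $t\to\infty$ and then $k,R\to\infty$,
\begin{equation}\label{eq:split}
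\int_A\E\Big[W^1(x)\big|Ze^{-S}-F_xe^{-S_{\rm cl}(x)}\big|+W^2(x)\big|Ze^{-S}-F_x\big|\Big]dx\to0 .
\end{equation}

To see this, let $\beta'\ge\beta$ and let $S'$ be defined like $S$ from the measures truncated with parameter $\beta'$. Each of the two differences in \eqref{eq:split} is at most
\[
\sup_x|Z-Z_x|+\min(1,S-S')+S'_{\rm rest}(x).
\]
Here $S'_{\rm rest}(x)$ is the contribution to $S'$ of $D(x,2e^{-k})$. For the first difference, we leave out of it the contribution of $D(x,Re^{-t})$ to the truncation of $\xi_t(f)$. By the Cauchy--Schwarz inequality and Proposition \ref{prop:L2}(i), the first term is negligible. So is the second if $\beta'$ is large, by Proposition \ref{prop:good}. For fixed $\beta'$, the third is negligible by Proposition \ref{prop:L2}(ii) with parameter $\beta'$. This proves \eqref{eq:split}.

We have $g(X_t(x))e^{-S_{\rm cl}(x)}=U(x)$ for all $x\in A$ outside a set of area $O(Re^{-t})$. Apply Lemma \ref{lem:palm} to $F_x$ and integrate over $A$. Let $J\to\infty$ along a sequence which realises the upper limit in the definition of $\kappa_\beta$, and then let $k,R\to\infty$. By \eqref{eq:split} and \eqref{eq:kappa},
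\begin{equation}\label{eq:ibpbeta}
\lim_{t\to\infty}\Big(\E\big[Ze^{-S}\widetilde\xi_t(\one_A\otimes g)\big]-c_\beta^{-1}\kappa_\beta(g)\,\E\big[Ze^{-S}\widetilde\Mc_t(A)\big]\Big)=0 .
\end{equation}

The assumptions on $S$ give $e^{-S}\xi_t(\one_A\otimes g)\le1$ and $e^{-S}\Mc_t(A)\le1/\inf_A\varphi$. By Proposition \ref{prop:good} and bounded convergence, removing the truncation changes each expectation in \eqref{eq:ibpbeta} by $o_\beta(1)$. Take first $A=A_0$ and $Z=1$. As $S$ is tight, the second expectation is bounded below as $t\to\infty$, uniformly in large $\beta$. The first is at most $1$, so $\kappa(g)<\infty$. Now \eqref{eq:ibp} follows in general by letting $\beta\to\infty$.

Finally, take $g\ge1$ on $[-2,1]$ and $\beta$ large. Lemma \ref{lem:palm} with $R=0$ and $F=1$, together with \eqref{eq:kappa}, gives
\[
\liminf_t\E[\widetilde\xi_t(\one_{A_0}\otimes g)]\ge c\liminf_t\E[\widetilde\Mc_t(A_0)]>0 .
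\]
By Proposition \ref{prop:L2}(i) and the Paley--Zygmund inequality, $\xi_t(\one_{A_0}\otimes g)$ exceeds a positive constant with probability bounded below. Since $S$ is tight, the first expectation in \eqref{eq:ibp} does not tend to $0$ for $A=A_0$ and $Z=1$. Hence $\kappa(g)>0$.
\end{proof}

\section{Vague convergence and identification of the limits}\label{sec:final}

For $g\in C_c^+$, let $\Psi(g):=\int_0^1\kappa(\lambda g)\,d\lambda/\lambda$. By Proposition \ref{prop:ibp}, $\Psi\not\equiv0$ and
\begin{equation}\label{eq:shift}
\Psi(g(\cdot+b))=e^{2b}\Psi(g).
\end{equation}

\begin{proposition}\label{prop:laplace}
The functional $\Psi$ is finite. For disjoint rectangles $A_1,\dots,A_q$ and $g_1,\dots,g_q\in C_c^+$,
\begin{equation}\label{eq:laplace}
\lim_{t\to\infty}\E\Big[Z\exp\Big(-\sum_l\xi_t(\one_{A_l}\otimes g_l)\Big)\Big]=\E\Big[Z\exp\Big(-\sum_l\Psi(g_l)\Mc(A_l)\Big)\Big].
\end{equation}
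\end{proposition}

\begin{proof}
Fix a rectangle $A$, $g\in C_c^+$ and $\delta>0$. Let $S_0=\xi_t(f_0)+\Mc_t(\varphi_0)$, where $f_0,\varphi_0\ge0$ are bounded, supported as in Proposition \ref{prop:ibp}, and vanish over $A$. For $\lambda\in(0,1]$, set $\Psi_\lambda:=\int_\lambda^1\kappa(lg)\,dl/l$ and
\[
S_\lambda:=S_0+\lambda\xi_t(\one_A\otimes g)+(\delta+\Psi_\lambda)\Mc_t(A),\qquad\Phi_t(\lambda):=\E[Ze^{-S_\lambda}].
\]
The function $\Phi_t$ is locally absolutely continuous, and for almost every $\lambda$,
\[
-\lambda\Phi_t'(\lambda)=\E\big[Ze^{-S_\lambda}\xi_t(\one_A\otimes\lambda g)\big]-\kappa(\lambda g)\,\E\big[Ze^{-S_\lambda}\Mc_t(A)\big].
\]
This tends to $0$ by Proposition \ref{prop:ibp}, and its absolute value is at most $1+\kappa(\lambda g)/\delta$. Hence
\begin{equation}\label{eq:interp}
\Phi_t(1)-\Phi_t(\lambda)\to0\quad\text{for every }\lambda\in(0,1].
\end{equation}

Suppose that $\Psi(g)=\infty$. Then $\Psi(lg)=\infty$ for all $l>0$. Apply \eqref{eq:interp} to $lg$ with $A=A_0$, $Z=1$ and $S_0=0$, and let $\lambda,\delta\to0$. We get
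\[
\limsup_t\E\big[e^{-l\xi_t(\one_{A_0}\otimes g)}\big]\le\P(\Mc(A_0)=0)<1\quad\text{for all }l>0 .
\]
This contradicts tightness, so $\Psi$ is finite.

Now let $\lambda,\delta\to0$ in \eqref{eq:interp}. By tightness, we can replace $\xi_t(\one_A\otimes g)$ by $\Psi(g)\Mc_t(A)$ in the exponent, with an error tending to $0$. We do so for each rectangle in turn and apply Theorem \ref{th:A}.
\end{proof}

\begin{proof}[Proof of Theorems \ref{th:super}, \ref{th:extremal} and \ref{th:max}]
If $\eps=e^{-t}/4$, then $\eps^{-2}=16e^{2t}$ and $m(|\log\eps|)=m(t)+2\log4+o(1)$. This changes $c_\gamma$, $c_*$ and $\Cc$ but not the form of the statements. So it suffices to prove the theorems for $\xi_t^\gamma$, $\xi_t$ and $X_t$.

By Proposition \ref{prop:tight}, $(B,\xi_t)$ is tight for the vague topology on $D\times\R$. Let $(B,\xi)$ be a limit point. It does not charge $\{x_0\}\times\R$. The variables $Z$ are stable under products and generate $\sigma(B)$. So, for rectangles whose boundaries are not charged by $\xi$, \eqref{eq:laplace} gives
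\begin{equation}\label{eq:cond}
\E\Big[\exp\Big(-\sum_l\xi(\one_{A_l}\otimes g_l)\Big)\,\Big|\,B\Big]=\exp\Big(-\sum_l\Psi(g_l)\Mc(A_l)\Big).
\end{equation}
This determines the law of $(B,\xi)$. Hence $(B,\xi_t)$ converges.

We now identify $\Psi$. We may assume that $\xi$ does not charge $\partial A_0\times\R$. Taking expectations in \eqref{eq:cond} for $A_0$ shows that $\Psi$ is continuous under uniform convergence with supports in a fixed compact set. So \eqref{eq:cond} holds almost surely for all $g$ at once. It follows that $e^{-u\Psi}$ is the Laplace functional of a random measure on $\R$ for some $u>0$. By \eqref{eq:shift} this is true for all $u>0$, so this random measure is infinitely divisible. By the L\'evy--Khinchin representation \cite[Theorem 3.20]{Kal17},
\[
\Psi(g)=\omega_0(g)+\int\big(1-e^{-\omega(g)}\big)\Lambda(d\omega)
\]
for a unique Radon measure $\omega_0$ and a unique measure $\Lambda$ on nonzero Radon measures. By uniqueness and \eqref{eq:shift}, translating by $b$ multiplies both $\omega_0$ and $\Lambda$ by $e^{2b}$.

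Since $\sup_{A_0}(X_t)_+$ is tight, for large $y$ we have
\[
\P\big(\xi(A_0\times(y,\infty))=0\big)>\P(\Mc(A_0)=0).
\]
This forces $\omega_0((y,\infty))=0$, hence $\omega_0=0$. It also forces $\Lambda(\mathrm{top}(\omega)>y)<\infty$, where $\mathrm{top}(\omega)$ is the supremum of the support. Therefore $\Lambda(\mathrm{top}(\omega)>y)=c_*e^{-2y}$ for all $y$, with $c_*<\infty$, and $c_*>0$ because $\Psi\not\equiv0$. Let $\Cc$ be the measure $\omega$ translated by $-\mathrm{top}(\omega)$, under $\Lambda(\,\cdot\,|\,\mathrm{top}(\omega)>0)$. By covariance, $\Lambda$ is the image of $2c_*e^{-2y}dy\otimes\mathrm{Law}(\Cc)$ under $(y,\Cc)\mapsto\Cc(\cdot-y)$. So \eqref{eq:cond} is the Laplace functional of the measure in Theorem \ref{th:extremal}.

By Proposition \ref{prop:tight}(i), the convergence in law of $(B,\xi_t(f))$ to $(B,\xi(f))$ extends to all continuous $f$ on $D\times\R$ with $|f(x,y)|\le Ce^{\gamma y}$ for some $\gamma>2$. For such $f$, $\xi(|f|)<\infty$ almost surely. This includes the compactly supported functions on $D\times(\R\cup\{+\infty\})$, which proves Theorem \ref{th:extremal}.

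Next take $f(x,y)=\varphi(x)e^{\gamma y}$. For $v\ge0$,
\[
\int_\R(1-e^{-ve^{\gamma y}})\,2e^{-2y}dy=\Gamma(1-2/\gamma)\,v^{2/\gamma}.
\]
We obtain Theorem \ref{th:super} with
\[
c_\gamma=c_*\,\Gamma(1-2/\gamma)\,\E\Big[\Big(\int e^{\gamma y}\,\Cc(dy)\Big)^{2/\gamma}\Big].
\]
This constant is positive, and it is finite because $\xi(f)<\infty$.

Finally, let $Q(y):=\P(\xi(D\times(y,\infty))=0)=\E[\exp(-c_*e^{-2y}\Mc(D))]$. The set of measures which do not charge $D\times(y,\infty)$ is vaguely closed, so $\limsup_t\P(\sup_DX_t\le y)\le Q(y)$. Conversely, let $y''<y'<y$ and take a continuous $g$ with $\one_{[y',\infty)}\le g\le\one_{(y'',\infty)}$. For every $c>0$,
\[
\limsup_t\P(\xi_t(\one_D\otimes g)\ge c)\le1-Q(y'').
\]
Proposition \ref{prop:tight}(ii) then gives $\limsup_t\P(\sup_DX_t>y)\le1-Q(y'')$. As $Q$ is continuous, Theorem \ref{th:max} follows.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:disc}}\label{app:A}

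Let $V$ be a linear combination of measures $\sigma_{z,\eta}$ supported in $\D$. Let $\Ac_V$ be the additive functional which is linear in $V$ and equals $\hs(z,\eta)^2$ for $V=\sigma_{z,\eta}$. For a measure $V$ with density $v$, this normalisation corresponds to $2\pi\int v(B_s)ds$. Let
\[
P_\theta(z):=\frac{1-|z|^2}{|e^{i\theta}-z|^2},\qquad\Ts\psi(w):=2\int\mathsf g(w,z)\psi(z)V(dz).
\]
Let $\nb_\theta$ be $\nb$ rotated by $\theta$, and let $\vartheta$ be the final angle of an excursion. Kac's moment formula reads, for $p\ge1$ and bounded $\psi$,
\begin{equation}\label{eq:kac}
\frac1{p!}\nb_\theta[\Ac_V^p\,\psi(\vartheta)]=\int_0^{2\pi}k_p(\theta,\theta')\psi(\theta')\frac{d\theta'}{2\pi},\qquad k_p(\theta,\theta'):=\int P_\theta\,\Ts^{p-1}P_{\theta'}\,dV .
\end{equation}
Set $\ks:=\sum_{p\ge1}\sup|k_p|$ and $\bar\ks:=\sum_{p\ge1}\int\Ts^{p-1}1\,dV$. Thus $\bar\ks$ is the mean of the kernel $\sum_pk_p$.

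\begin{lemma}\label{lem:FK}
If $V$ is supported in $\overline D(0,1/2)$ and $\ks\le1/8$, then $\mathbf E^{r,a}[e^{\Ac_V}]\le C\exp\big(r^2(\bar\ks+4\ks^2)\big)$, where $C$ is universal.
\end{lemma}

\begin{proof}
The excursions reaching $\overline D(0,1/2)$ have finite $\nb$-measure, and \eqref{eq:kac} bounds $\nb_\theta[\cosh\Ac_V-1]$. Hence $\sup_\theta\nb_\theta[e^{|\Ac_V|}-1]<\infty$. So the operator $\psi\mapsto\big(\theta\mapsto\nb_\theta[(e^{\Ac_V}-1)\psi(\vartheta)]\big)$ has kernel $\sum_pk_p$. Let $\mathsf K_u$ be this operator conjugated by the rotation of angle $a(r^2-u)$. Let $\mathsf L$ be the generator of $\mathsf C$ on the circle, which multiplies the $k$-th Fourier mode by $-|k|/2$.

Let $\psi_u(\theta)$ be the expectation of $\prod_{l>r^2-u}e^{\Ac_V(e_l)}$ given $\mathsf C_{r^2-u}=\theta$, where the excursions are rotated by $\Theta_l$. These functions are bounded, by the above. Write each factor as $1+b_l$ and use $\prod_l(1+b_l)=1+\sum_lb_l\prod_{l'>l}(1+b_{l'})$. The compensation formula gives
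\begin{equation}\label{eq:duhamel}
\psi_u=1+\int_0^ue^{(u-u')\mathsf L}\,\mathsf K_{u'}\psi_{u'}\,du' .
\end{equation}

We work in $L^2(d\theta/2\pi)$. Write $\psi=c+\psi^\perp$, with $c$ constant and $\psi^\perp$ of mean zero. We have $\langle1,\mathsf K_u1\rangle=\bar\ks$ and $|\bar\ks|\le\|\mathsf K_u\|\le\ks$. Whatever the rotation,
\[
\langle\psi,(\mathsf L+\mathsf K_u-\bar\ks)\psi\rangle\le-\tfrac12\|\psi^\perp\|^2+2\ks|c|\,\|\psi^\perp\|+2\ks\|\psi^\perp\|^2\le4\ks^2c^2 .
\]
The energy identity for \eqref{eq:duhamel}, obtained by summing over Fourier modes, yields $\|\psi_u\|\le e^{(\bar\ks+4\ks^2)u}$. Finally, $e^{\mathsf L}$ and $\mathsf K_u$ have bounded kernels. Applying \eqref{eq:duhamel} on $[(u-1)_+,u]$ gives the same bound for $\|\psi_u\|_\infty$, up to a universal factor. We conclude by taking $u=r^2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:disc}(i)]
Let $\sigma,\sigma'$ correspond to two admissible pairs $(z,\eta)$ at distance $\delta$, and let $V=\lambda(\sigma-\sigma')$. On $\overline D(0,1/2)$,
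\[
|\mathsf g(w,z)-\mathsf g(w',z)|\le C|w-w'|^{3/4}\big(|w-z|^{-3/4}+|w'-z|^{-3/4}\big),\qquad\int|w-z|^{-3/4}\sigma(dz)\le C .
\]
We couple $\sigma$ and $\sigma'$ by the affine map which moves points by at most $2\delta$. Write $\|\cdot\|_{1/2}$ for the $\frac12$-H\"older norm and $[\cdot]_{3/4}$ for the $\frac34$-H\"older seminorm. We obtain
\[
\Big|\int\psi\,dV\Big|+\|\Ts\psi\|_\infty\le C|\lambda|\delta^{1/2}\|\psi\|_{1/2},\qquad[\Ts\psi]_{3/4}\le C|\lambda|\,\|\psi\|_\infty .
\]
By interpolation, $\|\Ts\psi\|_{1/2}\le C|\lambda|\delta^{1/6}\|\psi\|_{1/2}$. If $|\lambda|\delta^{1/6}$ is small enough, then $\ks\le C|\lambda|\delta^{1/6}$. As $V$ has mass zero, also $|\bar\ks|\le C\lambda^2\delta^{1/3}$. For $V=\lambda\sigma$ with $\lambda$ small, we simply have $\ks=O(|\lambda|)$ and $\bar\ks=\lambda+O(\lambda^2)$.

Let $N$ be either $\delta^{-1/6}(\Ac_\sigma-\Ac_{\sigma'})$ or $\Ac_\sigma-r^2$. By Lemma \ref{lem:FK}, $\mathbf Ee^{\lambda N}\le Ce^{Cr^2\lambda^2}$ for $|\lambda|\le c$. Taking $\lambda$ to be a small multiple of $\pm v/(r+v)$ gives
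\[
\mathbf P\big(|N|\ge v(r+v)\big)\le Ce^{-cv^2}.
\]
Let $v\ge1$. For each $i\ge0$, apply this with $(i+1)v$ to the $O(8^i)$ pairs of neighbouring points in a $2^{-i}$-net. By chaining, and after changing the constants, the $\frac17$-H\"older norm of $\hs^2-r^2$ is at most $v(r+v)$ outside an event of probability $Ce^{-cv^2}$.

In that case $|\hs-r|\le2v$. If $r\ge4v$, then $\hs\ge r/2$ and the increments of $\hs$ are at most $2v\delta^{1/7}$. If $r<4v$, they are at most $(5v^2\delta^{1/7})^{1/2}$. In both cases $\Delta\le Cv$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:disc}(ii)]
Let $V=(\sigma_{0,e^{-d}}+\sigma_{z,e^{-d}})/b$, with $b>0$ to be chosen. The two centres are at distance $1/e$, so $\Ts1\le(2d+C_0)/b$ for a universal $C_0$. Moreover $P_\theta\le3$ on the support of $V$. With $b:=r+2d+C_0+144$, summing geometric series gives
\[
\bar\ks\le\frac2{r+144},\qquad\ks\le\frac{18}{r+144}\le\frac18 .
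\]
So $\mathbf Ee^{\Ac_V}\le Ce^{2r}$ by Lemma \ref{lem:FK}. Since $2\hs\le\hs^2/b+b$, the expectation in (ii) is at most $Ce^{2r+2b}\le C'e^{4r+4d}$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:disc}(iii)]
For $k\ge1$ let $I_k:=\int_0^{r^2}e^{-ik\Theta_l}dl$. Expand $|I_k|^6$ and order the six times as $l_1<\dots<l_6$. The increments of $\mathsf C$ over $[l_1,l_2]$, $[l_3,l_4]$ and $[l_5,l_6]$ appear with coefficients which are odd multiples of $k$. Hence
\begin{equation}\label{eq:Ik}
\mathbf E|I_k|^6\le6!\,(2r^2)^3 .
\end{equation}
Define
\[
\Hc(z):=\frac1{2r}\int_0^{r^2}(P_{\Theta_l}(z)-1)\,dl=\frac1r\,\mathrm{Re}\sum_{k\ge1}z^kI_k .
\]
The moment bound on $\Hc$ follows from \eqref{eq:Ik}. The first process in (iii) is a Bessel process minus its starting point, so it is tight as $r\to\infty$. The second is tight by (i) and the bound on $\Hc$.

It remains to identify the finite-dimensional limits. Let
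\[
N_V:=\Ac_V-\int_0^{r^2}\nb_{\Theta_l}[\Ac_V]\,dl .
\]
By \eqref{eq:kac} and the mean value property, $N_V=\hs(z,\eta)^2-r^2-2r\Hc(z)$ when $V=\sigma_{z,\eta}$. For general $V$, set
\[
q(\theta):=\nb_\theta\Big[e^{i\Ac_V/2r}-1-\frac{i\Ac_V}{2r}\Big]=-\frac{\nb_\theta[\Ac_V^2]}{8r^2}+O(r^{-3}).
\]
The exponential martingale of the Poisson point process is bounded, and gives
\[
\mathbf E\exp\Big(\frac{iN_V}{2r}-\int_0^{r^2}q(\Theta_l)\,dl\Big)=1 .
\]
By \eqref{eq:kac}, $\theta\mapsto\nb_\theta[\Ac_V^2]$ is smooth with mean $4\iint\mathsf g\,dVdV$. By \eqref{eq:Ik}, the bounded variable $\int_0^{r^2}q(\Theta_l)dl$ therefore converges in probability to $-\frac12\iint\mathsf g\,dVdV$. So $N_V/2r$ converges in law to a centred Gaussian variable of variance $\iint\mathsf g\,dVdV$. We conclude by noting that $\Hc(0)=0$ and that $\hs-r-(\hs^2-r^2)/2r\to0$ in probability.
\end{proof}

\section{Proof of Lemma \ref{lem:bridge}}\label{app:B}

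Consider a Brownian motion on $[0,T]$ started at $a$. Its minimum $-v$, the time $u$ of this minimum and its endpoint $b$ have joint density \cite[Proposition 2.8.15]{KS91}
\[
\frac{(a+v)(b+v)}{\pi(u(T-u))^{3/2}}\exp\Big(-\frac{(a+v)^2}{2u}-\frac{(b+v)^2}{2(T-u)}\Big).
\]
The exponential is at most $e^{-(a-b)^2/(2T)}$. So under $\mathsf P_{a,b}$, the density of $(v,u)$ is at most
\[
C(a+v)(b+v)\,T^{-1}(u\wedge(T-u))^{-3/2}.
\]
On $\{Y\ge-\zeta_T\}$ we have $u\wedge(T-u)\ge v^{10}$ when $v\geq0$. Integrating over $u$, we get for $M'\ge1$
\begin{equation}\label{eq:min}
\mathsf P_{a,b}(Y\ge-\zeta_T,\ \min Y<-M')\le C\frac{(1+a)(1+b)}T\int_{M'}^\infty v^{-3}dv .
\end{equation}
On the other hand, $\mathsf P_{a,b}(Y\ge-M')\le2(a+M')(b+M')/T$. Taking $M'=1$ proves (i).

For (ii), choose $M'$ so that the integral in \eqref{eq:min} is small. Conditioned on $Y\ge-M'$, the process $Y+M'$ is a three-dimensional Bessel bridge. It stochastically dominates the Bessel bridge from $0$ to $0$. On each half of $[0,T]$, up to time reversal, the latter has density at most $2^{3/2}$ with respect to a three-dimensional Bessel process $\mathsf R$ started at $0$. So the conditional probability of the event in (ii) is at most
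\[
2^{5/2}\,\P\big(\exists s\ge k:\ \mathsf R_s\le M'+M\zeta(s)\big).
\]
This tends to $0$ as $k\to\infty$, because $\mathsf R_s/\zeta(s)\to\infty$ almost surely.

For (iii), the conditioned bridge is the norm of a Brownian bridge in $\R^3$ from a point of norm $a$ to a random point of norm $b$. It is therefore at most $a+bs/T+|\mathbf w_s-s\mathbf w_T/T|$, where $\mathbf w$ is a standard Brownian motion in $\R^3$. With probability tending to $1$ as $k\to\infty$, $|\mathbf w_s|\le k/2+s/16$ for all $s\geq0$. The bridge is then at most $a+k+s/4$. \qed

\end{document}
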